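\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HH}{\mathcal{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{open}[thm]{Open problem}

\title{Pathwise uniqueness for time change equations with several clocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$$X(t)=x_0+\sum_{k=1}^m w_k\left(\int_0^t\beta_k(X(s))\,ds\right)
+\int_0^tF(X(s))\,ds.$$
When the paths $w_k$ are independent Brownian motions, this is Kurtz's representation of a diffusion as a multiple time change. Its pathwise uniqueness has remained an open problem, even for smooth coefficients.

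We prove that the solution is unique if the coefficients are of class $C^{1,1}$ and the rates $\beta_k$ are positive. The result is deterministic. It holds for all paths with finite variation with respect to the gauge $x^2/\log\log(1/x)$, and hence for almost all paths of arbitrary semimartingales. It becomes false if the iterated logarithm is raised to any power larger than one. If the rates are allowed to vanish, we show that the Brownian equation can have smooth coefficients and no strong solution.

\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 60H10, 34A12, 60J60, 60G17.

\medskip
\noindent{\bf Key words:} multiple time change, pathwise uniqueness, strong solution, non-Lipschitz differential equation, generalized variation.
\end{abstract}

\section{Introduction}

Let $w_1,\dots,w_m$ be paths in $\re^d$. Given nonnegative functions $\beta_1,\dots,\beta_m$ (the \emph{rates}) and a vector field $F$ (the \emph{drift}), we consider the equation
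\begin{equation}\label{eq:main}
X(t)=x_0+\sum_{k=1}^m w_k(\tau_k(t))+\int_0^tF(X(s))\,ds,
\qquad
\tau_k(t)=\int_0^t\beta_k(X(s))\,ds.
\end{equation}
Each path is run according to its own \emph{clock} $\tau_k$, whose speed depends on the state of the whole system.

The main example is $w_k=\zeta_kB_k$, where $\zeta_k\in\re^d$ and the $B_k$ are independent real Brownian motions. In this case \eqref{eq:main} is the time change counterpart of the It\^o equation
\begin{equation}\label{eq:ito}
dX=\sum_{k=1}^m\zeta_k\sqrt{\beta_k(X)}\,dB_k+F(X)\,dt.
\end{equation}
It appears in the work of Kurtz \cite{k78,k80}, and it is the form in which diffusion approximations of population processes and reaction networks naturally arise. Its weak theory is classical, because nonanticipating solutions solve the martingale problem associated with \eqref{eq:ito} (see \cite[Chapters 6 and 11]{ek}).

A different question is whether the paths determine the solution. Setting $Z(t):=x_0+\int_0^tF(X(s))\,ds$, we can write \eqref{eq:main} as the autonomous system
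\begin{equation}\label{eq:ode}
\tau_k'=\beta_k\Big(Z+\sum_{j=1}^m w_j(\tau_j)\Big),
\qquad
Z'=F\Big(Z+\sum_{j=1}^m w_j(\tau_j)\Big).
\end{equation}
For Brownian paths the right-hand side is in general only H\"older continuous with exponents below $1/2$, however smooth the coefficients are. Kurtz points out this obstacle in \cite{k14}, where he observes that no general pathwise uniqueness result is known beyond the case $m=1$.

To our knowledge, the available results need a special structure. With one clock and no drift the equation is solved by separation of variables (see \cite{volk} and \cite[Chapter 6]{ek}). With Poisson paths it is solved from one jump to the next. Paths of bounded variation, with positive rates, fall within Bressan's theory of fields with bounded directional variation \cite{bressan}. Order arguments are available for two clocks without drift, where the orbits solve a scalar equation, and for the monotone systems that represent affine processes \cite{cpu}. For recent work on uniqueness for other random H\"older fields we refer to \cite{chr}.

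In this paper we answer the question for regular coefficients, with any number of clocks and in any dimension.
\begin{itemize}
\item If the rates are positive and the coefficients are locally $C^{1,1}$, the answer is yes (Theorems~\ref{thm:main} and~\ref{thm:strong}). Uniqueness holds among all solutions, anticipating or not, so that it is path-by-path uniqueness in the sense of Davie \cite{davie1}. The Brownian motions can be replaced by arbitrary semimartingales, with jumps and with any mutual dependence.
\item If the rates may vanish, the answer is no, even when \eqref{eq:ito} has smooth coefficients with bounded derivatives (Theorem~\ref{thm:counter}).
\end{itemize}
We also find the exact path regularity needed for uniqueness, on a scale of generalized variations. Brownian paths turn out to lie at the last exponent for which uniqueness holds.

Our starting point is an idea of Ghisi and Gobbino \cite{gg}. They proved uniqueness for Kirchhoff equations by taking the argument of the non-Lipschitz term as the independent variable. That term then becomes a coefficient, the same for all solutions. In \eqref{eq:ode} there are $m$ non-Lipschitz terms with $m$ different arguments, and no single variable serves for all of them. We proceed in two steps.

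The first step is a \emph{variable change for each clock}. Where two solutions of \eqref{eq:ode} are at distance at most $h$, we linearize the coefficients on time intervals of length comparable to $h$. This separates the paths, and in the term containing $w_k$ we use the $k$-th clock as the variable. The contributions of the two solutions then cancel up to boundary terms, and we are left with a linear recursion for their difference.

The second step estimates the \emph{cost of doubling}. We control the recursion by Young's argument of removing points from a partition \cite{young}, in the multiplicative form familiar from rough path theory \cite{davie2,fpm}. It shows that the distance cannot grow from $2^{-j-1}$ to $2^{-j}$ unless the paths spend an amount of variation of order at least $1/(j\log j)$. These amounts are not summable, and uniqueness follows as in Osgood's criterion.

Section~\ref{sec:statements} contains the definitions and the statements, section~\ref{sec:proofs} the proofs, and section~\ref{sec:open} some questions that we leave open.

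\section{Preliminaries and statements}\label{sec:statements}

A \emph{path} is a c\`adl\`ag function $w:[0,+\infty)\to\re^d$ with $w(0)=0$. The coefficients are defined in an open set $U\subseteq\re^d$. A \emph{solution} in $[0,T]$ is a c\`adl\`ag function $X$, with values in a compact subset of $U$, which satisfies \eqref{eq:main} for every $t\in[0,T]$. We write $C^{1,1}_{loc}$ for functions with locally Lipschitz first derivatives.

For $a\geq0$ and $x>0$ we set
$$L(x):=\log\log\left(e^e+\frac1x\right),
\qquad
\psi_a(x):=\frac{x^2}{L(x)^a},
\qquad \psi_a(0):=0.$$
The function $L$ is decreasing and larger than $1$. The function $\psi_a$ is an increasing homeomorphism of $[0,+\infty)$, and
\begin{equation}\label{eq:doubling}
\psi_a(x)\leq x^2,\qquad \psi_a(2x)\leq C_a\psi_a(x).
\end{equation}
The $\psi_a$-variation of a function $w$ in an interval $I$ is
$$V_a(w;I):=\sup\Big\{\sum_{i=1}^n\psi_a(|w(s_i)-w(s_{i-1})|):
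n\geq1,\ s_0<\dots<s_n\text{ in }I\Big\}.$$
It is superadditive with respect to $I$, and it does not increase under nondecreasing reparametrizations. By \eqref{eq:doubling}, it is finite if and only if it is finite for each component of $w$.

We call a path \emph{admissible} if $V_1(w;[0,T])<+\infty$ for every $T>0$. The following results are due to Taylor \cite{taylor} and Monroe \cite{monroe}, respectively.

\begin{thmbibl}\label{thm:tm}
\begin{enumerate}
\item[(1)] Almost every path of a real Brownian motion is admissible, and has infinite $\psi_a$-variation in $[0,1]$ for every $a<1$.
\item[(2)] Every real semimartingale starting at $0$ has the same law as a process $(B(T_s))_{s\geq0}$, where $B$ is a Brownian motion and $(T_s)$ is a nondecreasing family of finite stopping times on a suitable filtered probability space.
\end{enumerate}
\end{thmbibl}

The variation of a c\`adl\`ag function can be computed on a fixed countable set of times. It follows that almost every path of an $\re^d$-valued semimartingale starting at $0$ is admissible.

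Our main result involves no probability.

\begin{thm}\label{thm:main}
Let $\beta_1,\dots,\beta_m:U\to(0,+\infty)$ and $F:U\to\re^d$ be of class $C^{1,1}_{loc}$. Let $w_1,\dots,w_m$ be admissible paths.

Then, for every $x_0\in U$ and $T>0$, equation \eqref{eq:main} has at most one solution in $[0,T]$.
\end{thm}

Suppose now that the paths are random. For $u\in[0,+\infty)^m$, let $\mathcal F_u$ be the completed $\sigma$-algebra generated by the variables $w_k(s)$ with $s\leq u_k$ and $1\leq k\leq m$. A solution is \emph{strong} if it is a measurable function of the paths, and each $\tau(t)=(\tau_1(t),\dots,\tau_m(t))$ is a stopping time, namely
\begin{equation}\label{eq:stop}
\{\tau_1(t)\leq u_1,\dots,\tau_m(t)\leq u_m\}\in\mathcal F_u
\qquad\forall u\in[0,+\infty)^m.
\end{equation}

\begin{thm}\label{thm:strong}
Let $U=\re^d$, and let the coefficients be bounded and as in Theorem~\ref{thm:main}.
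\begin{enumerate}
\item[(1)] For all admissible paths and every $x_0$, there is exactly one solution $X$ in $[0,+\infty)$.
\item[(2)] Let $w_k^n$ be arbitrary paths converging locally uniformly to admissible paths $w_k$. Let either $\pi_n(t)=t$ or $\pi_n(t)=\lfloor nt\rfloor/n$, and let $X^n$ be c\`adl\`ag functions such that
\begin{equation}\label{eq:approx}
X^n(t)=x_0+\sum_{k=1}^m w_k^n\Big(\int_0^{\pi_n(t)}\beta_k(X^n(s))\,ds\Big)
+\int_0^{\pi_n(t)}F(X^n(s))\,ds.
\end{equation}
Then $X^n(t)\to X(t)$ for all but countably many $t$. The convergence is locally uniform if the paths $w_k$ are continuous.
\item[(3)] If $w_1,\dots,w_m$ are semimartingales starting at $0$, defined on the same probability space, then the solution is almost surely unique, and it is strong.
\end{enumerate}
\end{thm}

The last result shows that the assumption on the paths is optimal in the scale $\psi_a$, and that positivity of the rates cannot be dropped.

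\begin{thm}\label{thm:counter}
\begin{enumerate}
\item[(1)] For every $a>1$ there is an equation \eqref{eq:main} with two distinct solutions, in which $m=2$, $F=0$, the rates are polynomials positive in $U$, and the paths are continuous with finite $\psi_a$-variation.
\item[(2)] Let $m=2$, $U=\re^3$, $x_0=0$, $F=e_3$, and $w_k=e_kB_k$, where $e_1,e_2,e_3$ is the canonical basis and $B_1,B_2$ are independent Brownian motions. There exist rates $\beta_1,\beta_2\geq0$, whose square roots are smooth and bounded with all their derivatives, such that \eqref{eq:main} almost surely has more than one solution in $[0,1]$, and has no strong solution.
\end{enumerate}
\end{thm}

\begin{rmk}
The null set in Theorem~\ref{thm:strong}(3) depends neither on $x_0$ nor on the coefficients. Statement (2) gives almost sure convergence of the Euler scheme. It also shows that, in contrast with \eqref{eq:ito}, the solution is stable under every uniform approximation of the Brownian paths.
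\end{rmk}

\begin{rmk}
Theorem~\ref{thm:main} is local and requires no ellipticity. For instance, mass action rates are positive polynomials in the open orthant. The diffusion approximation of any mass action network is therefore pathwise unique until it reaches the boundary or explodes.
\end{rmk}

\begin{rmk}\label{rmk:c1a}
In Theorem~\ref{thm:main} one cannot replace $C^{1,1}$ by $C^{1,\alpha}$ with $0<\alpha<1$. By Assouad's theorem \cite{assouad} there is a path $w$ in some $\re^q$ such that $|w(t)-w(s)|^2$ is comparable to $|t-s|$. This path is admissible. In $\re^q\times\re^q$ take $w_1=(w,0)$, $w_2=(0,w)$, $x_0=0$, $F=0$, $\beta_1=1$, and $\beta_2(z_1,z_2)=1+|z_1-z_2|^{1+\alpha}$. Then $\delta(t):=\tau_2(t)-t$ solves
$$\delta'=|w(t+\delta)-w(t)|^{1+\alpha},\qquad\delta(0)=0,$$
whose right-hand side is comparable to $\delta^{(1+\alpha)/2}$. One solution is $\delta\equiv0$. Solutions with $\delta(0)=\ep>0$ are larger than $ct^{2/(1-\alpha)}$, with $c>0$ independent of $\ep$, and a limit point as $\ep\to0$ is a second solution.
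\end{rmk}

\section{Proofs}\label{sec:proofs}

\subsection{Technical lemmata}

We write $\psi:=\psi_1$ and $V:=V_1$, and we set
$$\varphi(y):=[\psi^{-1}(y)]^2,
\qquad
S(v,n):=\sum_{i=1}^n\varphi\left(\frac{2v}{i}\right).$$
The function $S$ is nondecreasing in both variables.

\begin{lemma}\label{lemma:sum}
\begin{enumerate}
\item[(1)] If $n$ nonnegative numbers $o_i$ satisfy $\sum\psi(o_i)\leq2v$, then $\sum o_i^2\leq S(v,n)$.
\item[(2)] If $v_j\geq0$ and $\sum_jv_j<+\infty$, then $\liminf_{j\to\infty}S(v_j,2^j)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $i$-th largest of the numbers $\psi(o_1),\dots,\psi(o_n)$ is at most $2v/i$. This proves (1).

If $0<x\leq1$ and $y=\psi(x)$, then $y\leq x$, and hence $x^2=yL(x)\leq yL(y)$. Thus $\varphi(y)\leq yL(y)$ for $0<y\leq\psi(1)$. Let $\ep>0$ and $y_j:=\ep/(j\log j)$. Since $\sum y_j=+\infty$, we have $2v_j\leq y_j$ for infinitely many $j$. When such a $j$ is large,
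$$S(v_j,2^j)\leq L(2^{-j}y_j)\sum_{i=1}^{2^j}\frac{y_j}{i}
\leq\ep\cdot\frac{j+1}{j}\cdot\frac{L(2^{-j}y_j)}{\log j}.$$
The right-hand side tends to $\ep$, which is arbitrary.
\end{proof}

The next lemma is Young's argument for products of matrices. We use the operator norm.

\begin{lemma}\label{lemma:young}
Let $\Gamma$ be a function on an interval $I$ with $v:=V(\Gamma;I)<+\infty$. Let $P(s,t)$, for $s<t$ in $I$, be square matrices such that
\begin{align}
|P(s,t)-\id|&\leq K|\Gamma(t)-\Gamma(s)|,\label{hp:p1}\\
|P(r,t)P(s,r)-P(s,t)|&\leq K|\Gamma(r)-\Gamma(s)|\cdot|\Gamma(t)-\Gamma(r)|
\qquad(s<r<t).\label{hp:p2}
\end{align}
Let $n\geq1$ and $S:=S(v,n)$, and assume that $\eta:=K(\sqrt S+4S)\leq1$.

Then for all $r_0<\dots<r_q$ in $I$, with $1\leq q\leq n$, the product
$\Pi:=P(r_{q-1},r_q)\cdots P(r_0,r_1)$ satisfies $|\Pi-\id|\leq\eta$.
\end{lemma}

\begin{proof}
We show by induction on $q$ that
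\begin{equation}\label{eq:ind}
|\Pi-P(r_0,r_q)|\leq4K\sum_{i=1}^{q-1}\varphi(2v/i).
\end{equation}
Since $|P(r_0,r_q)-\id|\leq K\sqrt{\varphi(v)}\leq K\sqrt S$, this implies $|\Pi-\id|\leq\eta$, and in particular $|\Pi|\leq2$.

For $q=1$ there is nothing to prove. For $q\geq2$ there is $p\in\{1,\dots,q-1\}$ such that
$$\psi(|\Gamma(r_p)-\Gamma(r_{p-1})|)+\psi(|\Gamma(r_{p+1})-\Gamma(r_p)|)\leq\frac{2v}{q-1},$$
because the sum over $p$ of the left-hand sides is at most $2v$. In $\Pi$ we replace $P(r_p,r_{p+1})P(r_{p-1},r_p)$ by $P(r_{p-1},r_{p+1})$. The products to the left and to the right of this pair have norm at most $2$ by the inductive assumption. Hence, by \eqref{hp:p2}, the replacement changes $\Pi$ by at most $4K\varphi(2v/(q-1))$. The new product has $q-1$ factors, and \eqref{eq:ind} follows.
\end{proof}

\subsection{A variable change for each clock}

Under the assumptions of Theorem~\ref{thm:main}, let $X$ and $\tilde X$ be two solutions in $[0,T]$. We can modify the coefficients outside a compact set containing their values. Thus we assume that
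$$b:=(\beta_1,\dots,\beta_m,F):\re^d\to\re^{m+d}$$
is bounded, that $Db$ is bounded and Lipschitz continuous, and that $\beta_k\geq\nu$ for some $\nu\in(0,1]$. The matrices
$$A_k(x):=\frac{Db(x)}{\beta_k(x)}$$
are then bounded and Lipschitz continuous. In this subsection and the next, all constants, including those implicit in $O(\cdot)$, depend only on $m$, $d$, $\nu$ and $b$.

Let $Y_k:=w_k\circ\tau_k$ and $\xi:=(\tau_1,\dots,\tau_m,Z)$, so that
\begin{equation}\label{eq:xi}
X=Z+\sum_{k=1}^mY_k,\qquad \xi'=b(X)\quad\text{almost everywhere}.
\end{equation}
We use a tilde for the same objects built from $\tilde X$. The difference $\delta:=\tilde\xi-\xi$ is Lipschitz continuous and vanishes at $0$. Its first $m$ components are $\delta_k=\tilde\tau_k-\tau_k$. Finally we set
$$\Gamma(t):=\big(t,Y_1(t),\dots,Y_m(t),\tilde Y_1(t),\dots,\tilde Y_m(t)\big).$$
Since the clocks are increasing and the paths are admissible, $V(\Gamma;[0,T])$ is finite. Moreover
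\begin{equation}\label{eq:XG}
|X(t)-X(s)|\leq C|\Gamma(t)-\Gamma(s)|.
\end{equation}

\begin{prop}\label{prop:key}
There are positive constants $\ep_0$ and $C_0$ with the following property. Let $h>0$, and let $I\subseteq[0,T]$ be an interval in which $|\delta|\leq h$. Let $n\geq1$, and let $s_{-1}<s_0<\dots<s_n$ be points of $I$ with constant spacing $h/\nu$.

If $S:=S(V(\Gamma;I),n)\leq\ep_0$, then
$$|\delta(s_n)-\delta(s_0)|\leq C_0\,h\,\big(\sqrt S+|I|\big).$$
\end{prop}

\begin{proof}
For $0\leq i\leq n-1$, let $o_i$ be the diameter of $\Gamma([s_{i-1},s_{i+1}])$. We have $o_i\geq h$, because time is a component of $\Gamma$. The intervals $[s_{i-1},s_{i+1}]$ with $i$ of a given parity do not overlap. Therefore $\sum\psi(o_i)\leq2V(\Gamma;I)$, and Lemma~\ref{lemma:sum} gives
\begin{equation}\label{eq:osum}
\sum_{i=0}^{n-1}o_i^2\leq S.
\end{equation}

\emph{Linearization.} Let us fix $i$ and $t\in[s_i,s_{i+1}]$. We claim that
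\begin{equation}\label{eq:window}
|w_k(r)-Y_k(t)|\leq o_i
\qquad\text{for every $r$ between $\tau_k(t)$ and $\tilde\tau_k(t)$,}
\end{equation}
endpoints included. Indeed, the one of these two clocks which is ahead at time $t$ has advanced by at least $h\geq|\delta_k(t)|$ during $[t-h/\nu,t]$. In that interval it has therefore taken both values $r$ and $\tau_k(t)$. Hence $w_k(r)$ and $Y_k(t)$ are two values in $[s_{i-1},s_{i+1}]$ of the same function, either $Y_k$ or $\tilde Y_k$.

Let $\bar x:=X(s_i)$ and $\bar y_k:=Y_k(s_i)$. From \eqref{eq:xi}, \eqref{eq:XG}, \eqref{eq:window}, and $|\tilde Z-Z|\leq h\leq o_i$, we see that in $[s_i,s_{i+1}]$
\begin{equation}\label{eq:near}
|Y_k-\bar y_k|+|\tilde Y_k-\bar y_k|+|X-\bar x|+|\tilde X-\bar x|\leq Co_i.
\end{equation}
Since $Db$ is Lipschitz continuous, almost everywhere in this interval we have
$$\delta'=b(\tilde X)-b(X)=Db(\bar x)\sum_{k=1}^m(\tilde Y_k-Y_k)+O(h+o_i^2).$$
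By \eqref{eq:near}, both $\tau_k'$ and $\tilde\tau_k'$ are equal to $\beta_k(\bar x)+O(o_i)$. Using \eqref{eq:near} once more we obtain
\begin{equation}\label{eq:split}
\delta'=\sum_{k=1}^mA_k(\bar x)\Big[(\tilde Y_k-\bar y_k)\tilde\tau_k'-(Y_k-\bar y_k)\tau_k'\Big]+O(h+o_i^2).
\end{equation}

\emph{Change of variable.} We integrate the $k$-th bracket over $[s_i,s_{i+1}]$. We use the variable $r=\tilde\tau_k(t)$ in the first term, and $r=\tau_k(t)$ in the second one. The two integrands become the same function of $r$, and the result is
\begin{align}
&\int_{\tilde\tau_k(s_i)}^{\tilde\tau_k(s_{i+1})}(w_k(r)-\bar y_k)\,dr
-\int_{\tau_k(s_i)}^{\tau_k(s_{i+1})}(w_k(r)-\bar y_k)\,dr\nonumber\\
&\qquad=Q_k(s_{i+1})-Q_k(s_i)+\delta_k(s_{i+1})\big(Y_k(s_{i+1})-Y_k(s_i)\big),
\label{eq:change}
\end{align}
where
$$Q_k(t):=\int_{\tau_k(t)}^{\tilde\tau_k(t)}(w_k(r)-Y_k(t))\,dr.$$
By \eqref{eq:window} we have $|Q_k|\leq ho_i$ in $[s_i,s_{i+1}]$.

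\emph{The recursion.} We absorb the terms $Q_k$ by setting
$$u_i:=\delta(s_i)-\sum_{k=1}^mA_k(X(s_i))Q_k(s_i)\qquad(0\leq i\leq n).$$
Since $|\delta'|\leq Co_i$ in $[s_i,s_{i+1}]$, for $0\leq i\leq n-1$ we have
\begin{equation}\label{eq:udelta}
|u_i-\delta(s_i)|+|u_i-\delta(s_{i+1})|+|u_{i+1}-\delta(s_{i+1})|\leq Cho_i.
\end{equation}
From \eqref{eq:split} and \eqref{eq:change} it follows that
\begin{align*}
u_{i+1}-u_i={}&\sum_{k=1}^m\delta_k(s_{i+1})A_k(X(s_i))\big(Y_k(s_{i+1})-Y_k(s_i)\big)\\
&-\sum_{k=1}^m\big[A_k(X(s_{i+1}))-A_k(X(s_i))\big]Q_k(s_{i+1})+O(h^2+ho_i^2).
\end{align*}
The second sum is $O(ho_i^2)$. By \eqref{eq:udelta}, replacing $\delta(s_{i+1})$ by $u_i$ in the first sum produces an error of the same order. Therefore
\begin{equation}\label{eq:rec}
u_{i+1}=P(s_i,s_{i+1})u_i+\rho_i,\qquad|\rho_i|\leq Ch(h+o_i^2),
\end{equation}
where, denoting by $u^{(k)}$ the $k$-th component of $u\in\re^{m+d}$,
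$$P(s,t)u:=u+\sum_{k=1}^mu^{(k)}A_k(X(s))\big(Y_k(t)-Y_k(s)\big).$$

\emph{Estimate of the recursion.} These matrices clearly satisfy \eqref{hp:p1}. They also satisfy \eqref{hp:p2}, because of \eqref{eq:XG} and the identity
\begin{align*}
\big[P(r,t)P(s,r)-P(s,t)\big]u={}&(P(r,t)-\id)(P(s,r)-\id)u\\
&+\sum_{k=1}^mu^{(k)}\big[A_k(X(r))-A_k(X(s))\big]\big(Y_k(t)-Y_k(r)\big).
\end{align*}
If $\ep_0\leq1$ is small enough, Lemma~\ref{lemma:young} applies. Every product of consecutive matrices $P(s_i,s_{i+1})$ then has norm at most $2$, and differs from $\id$ by at most $C\sqrt S$.

By \eqref{eq:osum} and \eqref{eq:udelta} we have
$$|u_0-\delta(s_0)|+|u_n-\delta(s_n)|\leq Ch\sqrt S,$$
and in particular $|u_0|\leq Ch$. Iterating \eqref{eq:rec}, and using \eqref{eq:osum} and $nh\leq|I|$, we find
$$|u_n-u_0|\leq C\sqrt S\,|u_0|+2\sum_{i=0}^{n-1}|\rho_i|\leq Ch\big(\sqrt S+|I|\big).$$
The last two inequalities give the conclusion.
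\end{proof}

\subsection{Uniqueness}

We prove Theorem~\ref{thm:main}. By \eqref{eq:xi} it is enough to show that $\delta\equiv0$. Assume that this is false. For all large $j$ we can define
$$t_j:=\min\{t\in[0,T]:|\delta(t)|=2^{-j}\},\qquad
I_j:=[t_{j+1},t_j],\qquad v_j:=V(\Gamma;I_j).$$
The sequence $t_j$ decreases strictly to a limit $t_*$. Hence $|I_j|\to0$, and $\sum v_j<+\infty$ by superadditivity.

We have $\delta(t_*)=0$, and thus $X(t_*)=\tilde X(t_*)$. Both solutions are right continuous, so that for all large $j$
\begin{equation}\label{eq:slow}
|\delta'|=|b(\tilde X)-b(X)|\leq\nu/8\qquad\text{almost everywhere in }I_j.
\end{equation}

Let $j$ be so large that \eqref{eq:slow} holds and $|I_j|\leq1$, and let $h:=2^{-j}$. Then $|\delta|\leq h$ in $I_j$, while $|\delta(t_j)-\delta(t_{j+1})|\geq h/2$. By \eqref{eq:slow} this forces $|I_j|\geq4h/\nu$.

Set $s_i:=t_{j+1}+(i+1)h/\nu$, and let $n$ be the largest index with $s_n\leq t_j$. Then $1\leq n\leq2^j$. The intervals $[t_{j+1},s_0]$ and $[s_n,t_j]$ have length at most $h/\nu$, so that \eqref{eq:slow} gives
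$$|\delta(s_n)-\delta(s_0)|\geq h/4.$$
By Proposition~\ref{prop:key}, for every large $j$ we therefore have
$$\text{either}\quad S(v_j,2^j)>\ep_0
\quad\text{or}\quad
\frac14\leq C_0\Big(\sqrt{S(v_j,2^j)}+|I_j|\Big).$$
It follows that $\liminf S(v_j,2^j)>0$, which contradicts Lemma~\ref{lemma:sum}. \qed

\subsection{Strong solutions}

We prove Theorem~\ref{thm:strong}. Let $X^n$ satisfy \eqref{eq:approx}, and let us fix $T>0$. The functions
$$\xi^n(t)=(\tau^n(t),Z^n(t)):=(0,x_0)+\int_0^tb(X^n(s))\,ds$$
are equi-Lipschitz. By \eqref{eq:approx} the functions $X^n$ are then equibounded in $[0,T]$. Hence the derivatives of the clocks $\tau_k^n$ have a common positive lower bound there.

Every subsequence of $\xi^n$ has a further subsequence converging uniformly to some $\xi=(\tau,Z)$, and each $\tau_k$ is strictly increasing. The function $X:=Z+\sum_kw_k\circ\tau_k$ is c\`adl\`ag. Along the subsequence, $X^n(t)\to X(t)$ whenever each $w_k$ is continuous at $\tau_k(t)$, and this excludes only countably many $t$. The convergence is uniform if the paths $w_k$ are continuous. By dominated convergence $X$ is a solution.

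The Euler scheme, namely \eqref{eq:approx} with $w_k^n=w_k$ and $\pi_n(t)=\lfloor nt\rfloor/n$, is an explicit recursion. Hence a solution exists. By Theorem~\ref{thm:main} it is unique, so that the whole sequence $\xi^n$ converges. This proves (1) and (2).

In the setting of (3), the paths are almost surely admissible by Theorem~\ref{thm:tm}. The Euler approximations are measurable functions of the paths, and hence so are $\xi$ and $X$.

Given $u$, let $\tau^u$ be the clocks of the solution driven by the stopped paths $w_k(\min\{\cdot,u_k\})$, which are again admissible. Then $\tau^u(t)$ is $\mathcal F_u$-measurable. If either $\tau(t)\leq u$ or $\tau^u(t)\leq u$ componentwise, the corresponding solution solves both equations in $[0,t]$, and by uniqueness $\tau(t)=\tau^u(t)$. The two events thus coincide almost surely, which proves \eqref{eq:stop}. \qed

\subsection{Counterexamples}

We prove the two statements of Theorem~\ref{thm:counter}.

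\paragraph{Rougher paths}

We identify $\re^4$ with $\mathbb C^2$, and we take $U=\{|z_1|<1,\ |z_2|<1\}$, $x_0=0$, $F=0$, and
$$\beta_1=1,\qquad\beta_2=1+\im(\overline{z_1}z_2),\qquad w_1=(w,0),\qquad w_2=(0,w),$$
where $w$ is a continuous complex valued path with $|w|\leq1/2$. Writing $\tau_2(t)=t+\delta(t)$, we reduce \eqref{eq:main} to
\begin{equation}\label{eq:area}
\delta'(t)=\im\big(\overline{w(t)}\,w(t+\delta(t))\big),\qquad\delta(0)=0.
\end{equation}
One solution is $\delta\equiv0$. To produce another one we use lacunary sums enclosing a large area, as in \cite{young}.

For $j\geq2$ and $u\in[0,1]$, let
$$f_j(u):=\frac{\sin^2(\pi u)}{\sqrt j}\sum_{n=j+1}^{2j}2^{-n/2}e^{2\pi i2^nu}.$$
Both $f_j$ and $f_j'$ vanish at $0$ and $1$. Summing geometric series we obtain, with constants independent of $j$,
\begin{equation}\label{eq:fj}
|f_j(u)-f_j(v)|^2\leq\frac Cj\min\{2^{-j},|u-v|\},\qquad|f_j''|\leq C8^j.
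\end{equation}
Moreover
$$\im(\overline{f_j}f_j')(u)=\frac{2\pi}{j}\sin^4(\pi u)
\sum_{n,p=j+1}^{2j}2^{(n-p)/2}\cos\big(2\pi(2^n-2^p)u\big).$$
The function $\sin^4(\pi u)$ has mean $3/8$ and frequencies $0,\pm1,\pm2$. Hence the terms with $n\neq p$ have zero integral over $[0,1]$. An integration by parts bounds their integrals over subintervals by $C2^{-(n+p)/2}$. Therefore
\begin{equation}\label{eq:fj-area}
\int_0^1\im(\overline{f_j}f_j')=\lambda:=\frac{3\pi}4,
\qquad
\Big|\int_u^1\im(\overline{f_j}f_j')\Big|\leq C\quad\forall u\in[0,1].
\end{equation}
We point out that $e^\lambda>8$.

Let $\ell_j:=1/(j\log^aj)$ and $t_j:=\sum_{p\geq j}\ell_p$, which is finite because $a>1$. Given a large integer $j_0$, we set
$$w(t):=f_j\left(\frac{t-t_{j+1}}{\ell_j}\right)
\qquad\text{for }t\in[t_{j+1},t_j],\ j\geq j_0,$$
and $w:=0$ elsewhere. This path is continuous, and $|w|\leq1/2$ if $j_0$ is large. The constants below do not depend on $j_0$.

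Let $s,t\in[t_{j+1},t_j]$, and suppose that $x:=|w(t)-w(s)|>0$. By \eqref{eq:fj} we have $L(x)\geq c\log j$ and $x^2\leq C|t-s|\log^aj$. Hence
$$\psi_a(|w(t)-w(s)|)\leq C|t-s|.$$
This extends to all $s$ and $t$ by \eqref{eq:doubling}, because $w$ vanishes at every $t_j$. Thus $w$ has finite $\psi_a$-variation.

We now solve the differential equation in \eqref{eq:area} backwards, starting from $\delta(t_{j_0})=e^{-\lambda j_0}$. For $t>0$ and $t+\delta>0$ its right-hand side is locally Lipschitz continuous, so that $\delta$ stays positive. We compare $\delta$ with
$$\delta_0(t):=\exp\Big(-\lambda j_0-\int_t^{t_{j_0}}\im(\overline ww')\Big).$$
By \eqref{eq:fj-area} we have $\delta_0\leq Ce^{-\lambda j}$ in $[t_{j+1},t_j]$. The derivative $w'$ has Lipschitz constant at most $C8^j\ell_j^{-2}$ in $[t_{j+1},+\infty)$. Hence Taylor's formula gives
$$\big|(\log(\delta/\delta_0))'\big|\leq C8^j\ell_j^{-2}\delta
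\qquad\text{in }[t_{j+1},t_j].$$
As long as $\delta\leq2\delta_0$, it follows that
$$|\log(\delta/\delta_0)|\leq C\sum_{j\geq j_0}(8e^{-\lambda})^j\ell_j^{-1},$$
and this is less than $\log2$ when $j_0$ is large. By continuation, $0<\delta<2\delta_0$ in the whole of $(0,t_{j_0}]$. In particular $\delta(t)\to0$ as $t\to0^+$, so that $\delta$ is a second solution of \eqref{eq:area}. Since a solution of \eqref{eq:main} determines its clocks, statement (1) is proved.

\paragraph{Vanishing rates}

We let two clocks run in turn, on intervals accumulating at $t=0$. The resulting recursion has no first step, as in Tsirelson's example \cite{tsirelson}.

For $n\geq1$, let $J_n:=[1/(n+1),1/n]$. By rescaling a fixed bump function we choose smooth functions $\chi_n\geq0$, supported in the interior of $J_n$, with $\int\chi_n^2=1$. Let $g:\re\to[1,2]$ be smooth, with bounded derivatives, and such that $g(y)=3/2+y/4$ for $|y|\leq1$. We set
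$$\beta_1(x):=g(x_2)\sum_{n\text{ odd}}4^{-n}\chi_n(x_3)^2,
\qquad
\beta_2(x):=g(x_1)\sum_{n\text{ even}}4^{-n}\chi_n(x_3)^2.$$
The supports are disjoint, and each derivative of $\chi_n$ grows polynomially in $n$. Hence $\sqrt{\beta_1}$ and $\sqrt{\beta_2}$ have the required regularity.

The third component of any solution is $t$. Let $B_n$ stand for $B_1$ if $n$ is odd, and for $B_2$ if $n$ is even. During $J_n$ only the clock of $B_n$ runs. Its value $r_n$ at time $1/n$ satisfies
\begin{equation}\label{eq:rn}
r_n=r_{n+2}+4^{-n}g\big(B_{n+1}(r_{n+1})\big),
\qquad r_n\in R_n:=[4^{-n},3\cdot4^{-n}].
\end{equation}
Conversely, every sequence satisfying \eqref{eq:rn} for all $n\geq1$ yields a solution in $[0,1]$, by integrating the rates on each $J_n$. We also observe that, if $r_{n+2}\in R_{n+2}$, the recursion automatically gives $r_n\in R_n$.

Let $\HH_n$ be the $\sigma$-algebra generated by the restrictions of $B_p$ to $[0,3\cdot4^{-p}]$, for all $p>n$. These $\sigma$-algebras decrease with $n$, and the increments of $B_n$ in $R_n$ are independent of $\HH_n$.

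\medskip
\emph{Separation estimate.} Let $1\leq q<N$. Let $\tilde B=(\tilde B_1,\tilde B_2)$ have the same law as $B=(B_1,B_2)$. Assume that, for every $n\leq N$, the difference $\tilde B_n-B_n$ is equal in $R_n$ to an $\HH_N$-measurable constant. For $n\leq N+1$, let $r_n,\tilde r_n\in R_n$ be $\HH_n$-measurable. Assume that for $n<N$ they satisfy \eqref{eq:rn} with $B$ and $\tilde B$, respectively. We claim that $D_n:=r_n-\tilde r_n$ satisfies
\begin{equation}\label{eq:sep}
\pr(|D_q|<64^{-q})\leq\pr(|D_N|<64^{-N})+\ep_q,
\end{equation}
where $\ep_q$ depends only on $q$ and tends to $0$ as $q\to\infty$.

Let $G_q$ be the event that $|B_k|\leq1$ and $|\tilde B_k|\leq1$ in $[0,4^{-q}]$ for $k=1,2$. On $G_q$, for $q\leq n<N$, the difference $D_n$ coincides with
$$\widehat D_n:=D_{n+2}+4^{-n-1}\big(B_{n+1}(r_{n+1})-\tilde B_{n+1}(\tilde r_{n+1})\big).$$
Conditionally on $\HH_{n+1}$, this variable is Gaussian with standard deviation $4^{-n-1}|D_{n+1}|^{1/2}$. Bounding its density we obtain
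$$\pr\big(|\widehat D_n|<64^{-n},\ |D_{n+1}|\geq64^{-n-1}\big)
\leq64^{-n}\,32^{n+1}=2^{5-n}.$$
Summing over $n$ we get \eqref{eq:sep}, with
$\ep_q:=2^{6-q}+4\,\pr(\max_{[0,4^{-q}]}|B_1|>1)$.

\medskip
\emph{Nonuniqueness.} For each $N$ we take $\tilde B=B$, and we start the two recursions from
$$r_N=4^{-N},\qquad\tilde r_N=2\cdot4^{-N},\qquad r_{N+1}=\tilde r_{N+1}=4^{-N-1}.$$
By \eqref{eq:sep} and Fatou's lemma, with probability at least $1-\ep_q$ we have $|D_q|\geq64^{-q}$ for infinitely many $N$. For each such outcome, a diagonal argument along these $N$ gives two sequences which satisfy \eqref{eq:rn} for all $n$ and differ at $n=q$. Letting $q\to\infty$, we conclude that almost surely there are at least two solutions.

\medskip
\emph{Nonexistence of strong solutions.} Assume that a strong solution exists. Its clocks at time $1/(n+1)$ are $r_{n+1}\leq3\cdot4^{-n-1}$ and $r_{n+2}\leq3\cdot4^{-n-2}$. By \eqref{eq:stop} they are $\HH_n$-measurable up to null sets, and by \eqref{eq:rn} so is $r_n$. Thus $r_n=\Phi_n(B)$ almost surely, where $\Phi_n$ is a Borel function of the restrictions that generate $\HH_n$.

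Let $\tilde B$ be obtained from $B$ by changing the sign of the increments of $B_{N+1}$ in the interval $[3\cdot4^{-N-3},4^{-N-1}]$. Let $\Delta_N$ be the increment of $B_{N+1}$ over this interval. It is $\HH_N$-measurable and Gaussian, with variance $13\cdot4^{-N-3}$. The pair $\tilde B$ has the same law as $B$, and $\tilde B_{N+1}=B_{N+1}-2\Delta_N$ in $[4^{-N-1},+\infty)$.

The separation estimate therefore applies with $\tilde r_n:=\Phi_n(\tilde B)$. We have $\tilde r_n=r_n$ for $n>N$, and hence $D_N=2\cdot4^{-N-1}\Delta_N$ on $G_N$. It follows that $\pr(|D_N|<64^{-N})\to0$ as $N\to\infty$. Let us fix $q$ with $\ep_q<1/4$. By \eqref{eq:sep}, for all large $N$,
$$\pr\big(|\Phi_q(B)-\Phi_q(\tilde B)|\geq64^{-q}\big)\geq1/2.$$
On the other hand, $\tilde B$ has the law of $B$ and converges uniformly to $B$ as $N\to\infty$. By Lusin's theorem, $\Phi_q(\tilde B)\to\Phi_q(B)$ in probability. This contradiction proves statement (2). \qed

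\section{Open problems}\label{sec:open}

We conclude with three questions that our results do not answer.

The first one is about the regularity of the coefficients. The example of Remark~\ref{rmk:c1a} uses the same path for both clocks. Independent paths may provide cancellations that a deterministic argument cannot see.

\begin{open}
Let the paths be independent Brownian motions, and let the rates be positive. Is the solution almost surely unique when the coefficients are only Lipschitz continuous?
\end{open}

The second one is about vanishing rates. In our Brownian counterexample the clocks stop and restart infinitely many times, and the rates vanish to infinite order.

\begin{open}
Let the paths be independent Brownian motions, and let the drift and the nonnegative rates be real analytic. Does \eqref{eq:main} have a local strong solution?
\end{open}

The last one is about approximation. We obtained the convergence in Theorem~\ref{thm:strong} by compactness, and therefore without a rate.

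\begin{open}
For Brownian paths and smooth positive rates, what is the almost sure rate of convergence of the Euler scheme \eqref{eq:approx}?
\end{open}

\begin{thebibliography}{99}

\bibitem{assouad} P.~Assouad, Plongements lipschitziens dans $\re^n$, \emph{Bull. Soc. Math. France} 111 (1983), 429--448.

\bibitem{bressan} A.~Bressan, Unique solutions for a class of discontinuous differential equations, \emph{Proc. Amer. Math. Soc.} 104 (1988), 772--778.

\bibitem{cpu} M.~E.~Caballero, J.~L.~P\'erez Garmendia, G.~Uribe Bravo, Affine processes on $\re_+^m\times\re^n$ and multiparameter time changes, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 1280--1304.

\bibitem{chr} M.~Colombo, E.~Hess-Childs, K.~Rowan, Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields, arXiv:2608.05931.

\bibitem{davie1} A.~M.~Davie, Uniqueness of solutions of stochastic differential equations, \emph{Int. Math. Res. Not.} (2007), rnm124.

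\bibitem{davie2} A.~M.~Davie, Differential equations driven by rough paths: an approach via discrete approximation, \emph{Appl. Math. Res. Express} (2008), abm009.

\bibitem{ek} S.~N.~Ethier, T.~G.~Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, New York, 1986.

\bibitem{fpm} D.~Feyel, A.~de La Pradelle, G.~Mokobodzki, A non-commutative sewing lemma, \emph{Electron. Commun. Probab.} 13 (2008), 24--34.

\bibitem{gg} M.~Ghisi, M.~Gobbino, A uniqueness result for Kirchhoff equations with non-Lipschitz nonlinear term, arXiv:0807.1411.

\bibitem{k78} T.~G.~Kurtz, Strong approximation theorems for density dependent Markov chains, \emph{Stochastic Process. Appl.} 6 (1978), 223--240.

\bibitem{k80} T.~G.~Kurtz, Representations of Markov processes as multiparameter time changes, \emph{Ann. Probab.} 8 (1980), 682--715.

\bibitem{k14} T.~G.~Kurtz, Weak and strong solutions of general stochastic models, \emph{Electron. Commun. Probab.} 19 (2014), no.~58.

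\bibitem{monroe} I.~Monroe, Processes that can be embedded in Brownian motion, \emph{Ann. Probab.} 6 (1978), 42--56.

\bibitem{taylor} S.~J.~Taylor, Exact asymptotic estimates of Brownian path variation, \emph{Duke Math. J.} 39 (1972), 219--241.

\bibitem{tsirelson} B.~S.~Tsirelson, An example of a stochastic differential equation having no strong solution, \emph{Theory Probab. Appl.} 20 (1975), 416--418.

\bibitem{volk} V.~A.~Volkonskii, Random substitution of time in strong Markov processes, \emph{Theory Probab. Appl.} 3 (1958), 310--326.

\bibitem{young} L.~C.~Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936), 251--282.

\end{thebibliography}

\end{document}
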